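\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,amscd}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\setenumerate{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{keylemma}[equation]{Key Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mct}{\mathcal{M}^{\mathrm{ct}}}
\newcommand{\Cv}{\mathcal{C}}

\begin{document}
\title{Mumford's conjecture for pure classes beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns Mumford's question \cite{Mu} about the characteristic classes of surface bundles, in degrees where these classes are no longer stable.

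Let $\M_{g,n}$ be the moduli stack of smooth curves of genus $g\ge2$ with $n$ marked points. A rational cohomology class on $\M_{g,n}$ is \emph{tautological} if it is a polynomial in the Miller-Morita-Mumford classes $\kappa_i$ and the cotangent classes $\psi_j$. Harer stability and the Madsen-Weiss theorem imply that all classes of degree $k\le(2g-2)/3$ are tautological, cf.\ \cite{Wa}, \cite{MW}, \cite{Lo}. In that range one can calculate in $\Omega^\infty MT(2)$, even integrally, as Madsen does for the Riemann-Roch formula in \cite{Mad}.

This approach ends at slope $2/3$, where relations among the $\kappa_i$ appear and the cohomology starts to depend on $g$. For large $g$, the closest earlier work beyond that point is the secondary stability theorem of Galatius, Kupers and Randal-Williams \cite{GKR}. It shows that the failure of stability is periodic up to degree $4g/5$, but it does not say what the classes are. We prove that the classes of algebraic geometry remain tautological up to degree $g-2$.

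\begin{theoremA}\label{A}
Let $g\ge2$ and $n\ge0$.
\begin{enumerate}
\item For $k\le g-2$, the image of $H^k(\Mbar_{g,n};\Q)\to H^k(\M_{g,n};\Q)$ consists of tautological classes. In particular it is zero for odd $k$.
\item Every algebraic cycle on $\M_{g,n}$ of codimension at most $(g-2)/2$ has a tautological rational cohomology class.
\end{enumerate}
\end{theoremA}

Theorem~\ref{A} is deduced from a statement with twisted coefficients, which also describes the relations. Let $\Gamma_{g,r}$ be the mapping class group of a surface $F_{g,r}$ of genus $g$ with $r$ boundary circles. Let $H$ be the first rational homology of the closed-up surface, and $V$ its dual. We view $B\Gamma_{g,r}$ as the stack of curves with non-zero tangent vectors at $r$ marked points. The groups $H^k(\M_g;V^{\otimes m})$ and $H^k(\Gamma_{g,1};V^{\otimes m})$ have weights $\ge k+m$, and their classes in $W_{k+m}$ are called \emph{pure}.

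The first of these groups is a K\"unneth summand in the cohomology of the fibre power $\Cv_g^m$ of the universal curve. Its tautological classes are those which are polynomials in the $\kappa_i$, the $\psi_j$ and the diagonals, cf.\ \cite{PTY}. The second group receives the restriction map from stable cohomology,
\begin{equation}\label{res}
H^k(\Gamma_{\infty,1};V^{\otimes m})\longrightarrow H^k(\Gamma_{g,1};V^{\otimes m}).
\end{equation}

Invariant theory supplies elements in the kernel of \eqref{res}, by an idea of Morita \cite{Mo}. Let $\omega=\sum a_i\wedge b_i\in\Lambda^2H$ be the invariant bivector, and let $x\in H^k(\Gamma_{\infty,1};V^{\otimes m}\otimes\Lambda^{2g+2}V)$. In large genus $G$, evaluation of the last factor on $\omega^{g+1}$ gives a stable class $x_G$. It depends polynomially on $G$, see \eqref{poly}. We call the value of this polynomial at $G=g$ a \emph{Pfaffian relation}. It vanishes in genus $g$, because there $\omega^{g+1}=0$.

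\begin{theoremA}\label{B}
Let $g\ge2$.
\begin{enumerate}
\item For $2k+m\le2g-3$, the image of \eqref{res} is the space of pure classes, and every pure class in $H^k(\M_g;V^{\otimes m})$ is tautological.
\item For $2k+m\le2g-1$, the kernel of \eqref{res} consists of the Pfaffian relations.
\end{enumerate}
\end{theoremA}

\begin{remark}
Thus the pure cohomology of $\Gamma_{g,1}$ is determined by generators and relations in the range of (i). We prove nothing about the classes of higher weight, cf.\ sect.~\ref{discussion}.
\end{remark}

The proof compares two operations on homology. One is the addition of a handle, $\sigma$. The other is the product with a generator $\mu$ of $H_2(\Gamma_{3,1};\Q)$. The key lemma, valid in all degrees, asserts that a pure class which is killed by a power of $\sigma$ is also killed by a power of $\mu$. It comes from the Lefschetz operator of the Jacobian, together with a calculation in genus three. On the other hand, no non-zero pure class in the range of Theorem~\ref{B}(i) is killed by powers of both. For this we need secondary stability with twisted coefficients up to slope one, which we derive from triple branched covers of the disc.

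The remaining sections are:
\begin{enumerate}[label=\arabic*.,start=2,noitemsep]
\item Arcs between three points
\item Triple covers and the main square
\item Weights
\item The key lemma
\item Proof of Theorems~\ref{A} and~\ref{B}
\item Discussion of the range
\item Appendix on boundary circles and coefficients
\end{enumerate}

\section{Arcs between three points}

Surfaces in this section are compact, connected and oriented, and $\Gamma(S)$ is the mapping class group relative to $\partial S$. Homology has rational coefficients.

A \emph{marked surface} is a surface $S$ with three distinct points $b_1,b_2,b_3\in\partial S$. A boundary circle without marked points is a \emph{hole}. If $S$ has genus $g$ and the marked points lie on $\nu$ circles, the \emph{size} of $S$ is
\[
n(S)=2g+\nu-1=1-\chi(S)-\#\{\text{holes}\}.
\]
A \emph{system} $\rho$ is an isotopy class of collections of arcs, each joining two different marked points, with disjoint interiors and connected complement. The empty system is allowed.

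The orientation of $S$ orders the arcs of $\rho$ at each $b_i$. In the surface $S_\rho$ obtained by cutting along $\rho$, the point $b_i$ is divided into an ordered set of \emph{corners}. We mark $S_\rho$ by the first corner at each $b_i$. The stabiliser of $\rho$ fixes each of its arcs, and equals $\Gamma(S_\rho)$.

Systems are the simplices of a simplicial complex. Its augmented chains with coefficients in $H_1(S_\rho)^{\otimes m}$ form a complex
\[
A(S;m)=\bigoplus_\rho H_1(S_\rho)^{\otimes m},
\]
where the summand of $\rho$ is placed in degree $|\rho|$, the number of arcs.

We use the following theorem of Harer, see \cite[Thm.~4.8]{Wa}.

\begin{theorem}[Harer]\label{harer}
Let $F$ have genus $h$. Let $\Delta_0,\Delta_1\subset\partial F$ be disjoint non-empty finite sets whose union meets $r$ boundary circles. The complex of non-separating collections of arcs from $\Delta_0$ to $\Delta_1$ is $(2h+r-3)$-connected.
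\end{theorem}

\begin{lemma}\label{ambient}
$H_dA(S;m)=0$ for $d<n(S)-m$.
\end{lemma}
\begin{proof}
For a system $\rho_0$, let $A_{\rho_0}$ be the quotient of $A(S;0)$ spanned by the systems containing $\rho_0$. Filter it by the number of arcs from $b_1$ to $b_2$. The graded pieces are indexed by the systems $\rho$ obtained from $\rho_0$ by adding such arcs.

The piece of $\rho$ is the augmented chain complex of Theorem~\ref{harer} for $S_\rho$, with the empty simplex in degree $|\rho|$. Here $\Delta_0$ consists of the corners at $b_3$, and $\Delta_1$ of the corners at $b_1$ and $b_2$. The only boundary circles of $S_\rho$ without corners are the holes of $S$, so $2h+r-1=n(S)-|\rho|$. Hence $A_{\rho_0}$ has no homology below degree $n(S)$.

Orient each arc towards the larger index. Intersection numbers give exact sequences
\[
0\to H_1(S_\rho)\to H_1(S)\to\Q^\rho\to0,
\]
natural in $\rho$. So we may replace the coefficients by the $m$'th tensor power of the complex $H_1(S)\to\Q^\rho$. Its term in degree $-i$ is a sum of copies of $(\Q^\rho)^{\otimes i}$. Summed over $\rho$, this is a direct sum of complexes $A_{\rho_0}$. Since $i\le m$, the lemma follows.
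\end{proof}

A system is \emph{good} if its arcs have a total order which induces the given orders at $b_1,b_2,b_3$. This total order is unique, as any two arcs have an endpoint in common. With two marked points, these are the disordered systems of Harr, Vistrup and Wahl \cite{HVW}, from whom we borrow the filtration used below. The good systems span a subcomplex $C(S;m)\subset A(S;m)$. We denote its homotopy orbits by
\[
K(S;m)=C(S;m)_{h\Gamma(S)}.
\]

\begin{theorem}\label{koszul}
$H_dK(S;m)=0$ for $2d+m<n(S)$.
\end{theorem}

The proof is by induction on the size, and needs a lemma about holes. If $\gamma$ is an arc from a marked point to a hole, we again mark $S_\gamma$ by first corners. Then $n(S_\gamma)=n(S)$, and good systems in $S_\gamma$ are good in $S$.

\begin{lemma}\label{hole}
Suppose that Theorem~\ref{koszul} holds for all surfaces of size $n=n(S)$ and all $m$. Then $H_dK(S_\gamma;m)\to H_dK(S;m)$ is onto for $2d+m\le n$.
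\end{lemma}
\begin{proof}
Let $\hat S$ be $S$ with the hole filled by a disc. The composite $K(S_\gamma;m)\to K(S;m)\to K(\hat S;m)$ is an equivalence. So it is enough to show that the second map is injective on $H_d$.

The orbit of a system is determined by the ordering of its ends, so $S$ and $\hat S$ have the same orbits of good systems. The stabilisers are related by the Birman extensions
\[
1\to\pi_1(U\hat S_\rho)\to\Gamma(S_\rho)\to\Gamma(\hat S_\rho)\to1,
\]
where $U$ denotes the unit tangent bundle. These are natural in $\rho$.

The kernel of $H_1(S_\rho)\to H_1(\hat S_\rho)$ is a trivial module $\Q$. This filters $H_1(S_\rho)^{\otimes m}$ with top quotient $H_1(\hat S_\rho)^{\otimes m}$, the other quotients being lower tensor powers. Next, $H_0(U\hat S_\rho)=\Q$, the group $H_1(U\hat S_\rho)$ is an extension of $H_1(\hat S_\rho)$ by $\Q$, and $H_2(U\hat S_\rho)=H_1(\hat S_\rho)$. There is no higher homology.

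Filter first the coefficients, and then by homological degree in $U\hat S_\rho$. We find that the homotopy fibre of $K(S;m)\to K(\hat S;m)$ is built by extensions from the complexes
\[
K(\hat S;m')\quad(m'<m),\qquad\qquad K(\hat S;m')[q]\quad(m'\le m+1,\ q\ge1).
\]
By hypothesis, none of them has homology in degree $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{koszul}]
Let $2d+m<n=n(S)$, and assume the theorem for smaller sizes. Write $A$, $C$, $\Gamma$ for $A(S;m)$, $C(S;m)$, $\Gamma(S)$. Lemma~\ref{ambient} gives $H_d(A_{h\Gamma})=0$, so it suffices to show that $H_{d+1}((A/C)_{h\Gamma})=0$.

Call a non-empty system \emph{bad} if none of its arcs is first at both of its ends. From any system we may remove, one at a time, arcs which are first at both ends. If nothing remains, the system is good. Otherwise what remains is its largest bad subsystem $\beta$, and the removed arcs form a good system in $S_\beta$. Conversely, adding a good system in $S_\beta$ to a bad system $\beta$ gives a system whose largest bad subsystem is $\beta$.

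Filtering $A/C$ by $|\beta|$, we get a spectral sequence
\[
E^1_{j,q}=\bigoplus_{\beta}H_qK(S_\beta;m)\ \Longrightarrow\ H_{j+q}\bigl((A/C)_{h\Gamma}\bigr).
\]
The sum is over the orbits of bad systems with $j\ge2$ arcs.

Suppose that $\beta$ meets $v$ of the marked points, and that cutting along it creates $h$ new holes. Then $n(S_\beta)=n-j-h$. A new hole contains no segment of $\partial S$, because each such segment has a first corner at one end. So it is a face of the connected ribbon graph $\beta$. This graph has at most $j-v+2$ faces, and at least one of them is not a hole. Therefore
\[
j-h\ge v-1\ge1.
\]
For $j+q=d+1$ we have
\[
2q+m\le n-2j+1=n(S_\beta)+1-(j-h).
\]
By induction the summand of $\beta$ vanishes if $j-h\ge2$, in particular if $v=3$.

In the remaining case $v=2$, $h=j-1\ge1$ and $2q+m\le n(S_\beta)$. Choose an arc $\gamma$ in $S_\beta$ from the third marked point to a corner on a new hole. That corner is not a first corner, so $\beta\cup\gamma$ is a bad system.

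Consider $d^1$ on the summand $H_qK(S_{\beta\cup\gamma};m)$ of $E^1_{j+1,q}$. The component which omits $\gamma$ maps onto $H_qK(S_\beta;m)$, by Lemma~\ref{hole}. Omitting any other arc leaves a system with $j$ arcs which meets all three marked points, so the other components have zero target. Thus $E^2_{j,q}=0$ whenever $j+q=d+1$.
\end{proof}

\section{Triple covers and the main square}

Let $t=(t_1,\dots,t_p)$ be a word in the three transpositions of $\{1,2,3\}$. It defines a triple cover of the square, with $p$ simple branch points and with sheets numbered along the bottom edge. The words are the objects of the \emph{Hurwitz groupoid}. Its morphisms are braids, acting by their lifts to the covers. Juxtaposition makes its chains into a differential graded algebra $R$, with an extra grading by $p$ which we also call size.

Given a marked surface $S$, glue the three intervals over the left edge of the square to small intervals around $b_1,b_2,b_3$. Mark the result $S\cdot t$ by the points over the midpoint of the right edge. Then $n(S\cdot t)=n(S)+p$. This is a right action of the Hurwitz groupoid on the groupoid of marked surfaces, and it leaves the holes untouched.

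Fix $m$. We obtain a right $R$-module, graded by size,
\[
M=\bigoplus_S C_*\bigl(\Gamma(S);H_1(S)^{\otimes m}\bigr),
\]
where $S$ runs over the diffeomorphism classes of marked surfaces with two labelled holes. Tensor products over algebras will be derived. The next lemma is a form of the Koszul complex of \cite{EVW}, \cite{RW}.

\begin{lemma}\label{identify}
$M\otimes_R\Q\simeq\bigoplus_SK(S;m)$.
\end{lemma}
\begin{proof}
Consider collections of disjoint paths from the midpoint of the right edge to distinct branch points. If there is at least one branch point they form a contractible complex, \cite[\S3]{HV}. So the homotopy orbits of the augmented chains form a left $R$-module equivalent to $\Q$. Its term with $p$ paths is free on the words of length $p$. Hence $M\otimes_R\Q$ is computed by a complex whose $p$'th term is indexed by pairs $(S',t)$ with $t$ of length $p$.

Each path lifts to an arc through the ramification point, joining two marked points. The $p$ lifts form a good system in $S'\cdot t$, with cut surface $S'$. Conversely, cutting the arcs of a good system $\rho$, from the last to the first, identifies $S$ with $S_\rho\cdot t$ for a unique word $t$. Omitting a path corresponds to omitting its arc, so the two complexes agree.
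\end{proof}

\begin{lemma}\label{nichols}
There is a map $R\to E$ of differential graded algebras, graded by size and equal to $\Q$ in size zero, such that:
\begin{enumerate}
\item $H_*(\Q\otimes_RE)$ vanishes in size $1$, and in size $j$ it is concentrated in degree $j$;
\item $H_*(E)=H_0(R)[X]$, where $X$ is central, of size $6$ and degree $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Fox-Neuwirth cell structures, which are compatible with juxtaposition, identify $R$ with the cobar construction on the dual of a quantum shuffle algebra $\mathfrak A$, \cite[\S\S3--4]{ETW}. In size $n$, the group $\operatorname{Ext}^p_{\mathfrak A}(\Q,\Q)$ corresponds to $H_{n-p}(R)$. The elements of size one generate the Nichols algebra $\mathfrak B\subset\mathfrak A$. In our case this is the $12$-dimensional Fomin-Kirillov algebra
\[
\mathfrak B=\Q\langle a,b,c\rangle/(a^2,\,b^2,\,c^2,\,ab+bc+ca,\,ba+ac+cb).
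\]
Let $E$ be the cobar construction on the dual of $\mathfrak B$.

The connected braided Hopf algebra $\mathfrak A$ is free over its Hopf subalgebra $\mathfrak B$. Therefore $H_*(\Q\otimes_RE)$ is dual to $\mathfrak A\otimes_{\mathfrak B}\Q$, which gives (i). By the theorem of \c Stefan and Vay \cite{SV}, $\operatorname{Ext}_{\mathfrak B}(\Q,\Q)$ is a polynomial ring over the quadratic dual $\mathfrak B^!=H_0(R)$, on one generator in $\operatorname{Ext}^4$ of size $6$. This is (ii).
\end{proof}

The ring $H_0(R)$ has the braid orbits of words as a basis. In each positive size there are three constant words. The other orbits are determined by the product of their letters; there are two of size $2$, and three of each size $\ge3$. The element $s=\sum_t(t,t)$, summed over the transpositions, is central of size $2$. The description of the basis shows that multiplication by $s$ is injective, and that
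\begin{equation}\label{top}
H_0(R)/(s)\ \text{ is concentrated in sizes }\le4.
\end{equation}

We now introduce the two stabilisations. Let $\sigma\in H_0(\Gamma_{1,1})$ be the class of a point, and let $\mu$ generate $H_2(\Gamma_{3,1})\cong\Q$. (It is called $\lambda$ in \cite{GKR}.) Choose two disjoint intervals in $\partial F_{g,r}$. Let $\sigma$ act by boundary connected sum along the first, and $\mu$ along the second. This gives the commutative square
\begin{equation}\label{square}
\begin{CD}
C_*(\Gamma_{g-4,r};H^{\otimes m})[2]@>\sigma>>C_*(\Gamma_{g-3,r};H^{\otimes m})[2]\\
@V\mu VV @VV\mu V\\
C_*(\Gamma_{g-1,r};H^{\otimes m})@>\sigma>>C_*(\Gamma_{g,r};H^{\otimes m}),
\end{CD}
\end{equation}
in which terms of negative genus are zero. Write $Y_{g,r}(m)$ for its total cofibre.

\begin{lemma}\label{gkr}
For each $r\ge1$ and $m$ there is a constant $c$ such that $H_dY_{g,r}(m)=0$ for $d<4g/5-c$, wherever the intervals lie. The same holds with $H_1(F_{g,r})$ in place of $H$.
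\end{lemma}

This is a routine consequence of \cite{GKR}; we give the deduction in the Appendix.

\begin{proposition}\label{secondary}
Place the two intervals on different boundary circles of $F_{g,2}$. Then $H_dY_{g,2}(m)=0$ for $2d+m\le2g-3$.
\end{proposition}
\begin{proof}
Let $\sigma$ and $\mu$ act on $M$, one at each hole. They commute with $R$, so the total cofibre $Y$ is a right $R$-module. We write $(n,d)$ for size and degree.

The complex $Y\otimes_R\Q$ is built from $M\otimes_R\Q$ and its shifts by $(2,1)$, $(6,3)$ and $(8,4)$. By Theorem~\ref{koszul} and Lemma~\ref{identify},
\begin{equation}\label{Ykoszul}
H_{n,d}(Y\otimes_R\Q)=0\quad\text{for }2d+m<n.
\end{equation}
Set $Y'=Y\otimes_RE$. Lemma~\ref{nichols}(i) shows that the cofibre of $Y\to Y'$ is built from shifts of $Y$ by $(j,j)$ with $j\ge2$. Lemma~\ref{gkr} then gives $H_{n,d}Y'=0$ for $d<2n/5-c$ and some $c$. The slopes $d/n$ of $X$ and $s$ are $1/3$ and $0$. So $X$ acts locally nilpotently on $H_*Y'$, and $s$ acts locally nilpotently on the homology of the cofibre $Y'/X$.

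Right multiplications by $X$ and $s$ on $E$ commute up to homotopy, so we may form their iterated cofibre $E/(X,s)$ as a left $E$-module. Its homology is $H_0(R)/(s)$. By \eqref{top} it is built from trivial modules $\Q$ in bidegrees $(j,0)$ with $j\le4$. Since $Y'\otimes_E\Q=Y\otimes_R\Q$, we obtain from \eqref{Ykoszul} that
\[
H_{n,d}\bigl(Y'/(X,s)\bigr)=0\quad\text{for }2d+m<n-4.
\]

Call $2d+m<n-4$ the range. It is preserved by $s$ and $X$, and by the shifts $(2,1)$ and $(6,3)$. So $s$ is injective on $H_*(Y'/X)$ in the range, and local nilpotence forces this homology to vanish there. The same argument with $X$ shows that $H_*Y'$ vanishes in the range.

Consequently, in the range, $H_{n,d}Y$ is a quotient of $H_{n,d+1}$ of the cofibre of $Y\to Y'$. The latter is built from subquotients of the groups $H_{n-j,\,d+1-j}Y$ with $j\ge2$. These lie in the range and have smaller degree. By induction on $d$, $H_*Y$ vanishes in the range.

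Now take $S=F_{g,5}$, with its marked points on three different circles, so that $n(S)=2g+2$. Filling in these three circles exhibits the square for $F_{g,2}$ as a retract of the square for $S$. This proves the proposition with coefficients $H_1(F_{g,2})^{\otimes m}$. The kernel of $H_1(F_{g,2})^{\otimes m}\to H^{\otimes m}$ is filtered by lower tensor powers of $H$, and induction on $m$ finishes the proof.
\end{proof}

\section{Weights}

From now on we use coefficients in $\Q_\ell$, which does not affect the theorems. Fix a Frobenius element $\Phi\in\operatorname{Gal}(\bar\Q/\Q)$ at a prime different from $\ell$. The stacks that occur below are smooth moduli stacks of curves of compact type, and $H$ is a local system of weight $-1$ on them.

By Deligne's theory, $H_k(\mathcal X;H^{\otimes m})$ is a sum of generalised eigenspaces of $\Phi$ with weights $\le-k-m$. The classes in the summand of weight $-k-m$ are called \emph{pure}. This summand is dual to the pure part of cohomology. The Gysin sequences show:
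\begin{equation}\label{inj}
\parbox{0.85\textwidth}{If $\mathcal U$ is an open substack of $\mathcal X$, or a $\mathbb G_m$-bundle over $\mathcal X$, then $H_*(\mathcal U;H^{\otimes m})\to H_*(\mathcal X;H^{\otimes m})$ is injective on pure classes.}
\end{equation}

We also use that gluing surfaces along boundary circles is $\Phi$-equivariant on the chain level. Indeed, give $\Mct_{g,r}$ the logarithmic structure defined by its boundary and by the $r$ tangent lines. Its Kato-Nakayama space is $B\Gamma_{g,r}$, and the gluing maps come from morphisms of log stacks over $\Q$; see \cite{Va} and \cite[\S8]{BDPW}.

Gluings at different circles commute strictly. The classes $\sigma$ and $\mu$ are eigenvectors of weights $0$ and $-2$, since $\mu$ is detected by $\kappa_1$. So in the situation of Proposition~\ref{secondary}, the square \eqref{square} is a square of complexes with $\Phi$-action, once its top row is twisted by the eigenvalue of $\mu$.

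\begin{proposition}\label{depth}
Let $z\in H_k(\Gamma_{g,1};H^{\otimes m})$, with $2k+m\le2g-3$.
\begin{enumerate}
\item If $z$ is pure, $\sigma z=0$ and $\mu^Nz=0$ for some $N$, then $z=0$.
\item If $\mu^Nz$ is divisible by $\sigma$ for some $N$, then so is $z$.
\end{enumerate}
\end{proposition}
\begin{proof}
An embedding $F_{g,1}\subset F_{g,2}$ induces a $\Phi$-equivariant map $i$ on homology. It commutes with $\sigma$ and $\mu$, because any two embeddings of $F_{g,1}\sqcup F_{h,1}$ in $F_{g+h,2}$ differ by a mapping class. Filling in the circle on which $\mu$ acts gives a left inverse of $i$ which commutes with $\sigma$. So it suffices to prove both statements for $i(z)$.

Let $Q_g$ be the cofibre of the bottom row of \eqref{square}, with $r=2$. Proposition~\ref{secondary} says that
\[
\mu\colon H_d(Q_g)\to H_{d+2}(Q_{g+3})\quad\text{is injective for }2d+m\le2g-3.
\]
The same then holds for $\mu^N$, and (ii) follows.

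For (i), write $i(z)=\partial e$ with $e\in H_{k+1}(Q_{g+1})$. We may take $e$ of weight $-k-m$. Since $\partial(\mu^Ne)=0$, the class $\mu^Ne$ comes from $H_{k+2N+1}(\Gamma_{g+3N+1,2};H^{\otimes m})$. All weights of this group are smaller than $-k-2N-m$, which is the weight of $\mu^Ne$. Hence $\mu^Ne=0$, and so $e=0$.
\end{proof}

\section{The key lemma}

In this section there is no restriction on degrees. Fix $m$ and put
\[
J=\bigoplus_{g\ge0}H_*(\Gamma_{g,1};H^{\otimes m}\otimes\Lambda^*H).
\]
The groups of interest form the summand $J_0$ belonging to $\Lambda^0H$.

Besides $\sigma$, there are two natural operators on $J$. The first, $\tau$, adds a handle with basis $a,b$ and multiplies the coefficient by $a\wedge b$. The second, $f$, multiplies the coefficient by $\omega$. It is the Lefschetz operator of the Jacobian, which is a known source of tautological relations, cf.\ \cite{Yin}. Since $\omega$ is additive under connected sum,
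\begin{equation}\label{comm}
\sigma\tau=\tau\sigma,\qquad f\tau=\tau f,\qquad f\sigma=\sigma f+\tau,\qquad f^{g+1}=0\ \text{ in genus }g.
\end{equation}

\begin{lemma}\label{tau}
An element of $J$ which is killed by a power of $\sigma$ is killed by a power of $\tau$.
\end{lemma}
\begin{proof}
By induction on the exponent, it is enough to treat $w$ of genus $g$ with $\sigma w=0$. Applying $f^j$ gives $\sigma f^jw=-j\tau f^{j-1}w$. Starting from $f^{g+1}w=0$, downward induction on $j$ yields $\tau^{g+1-j}f^jw=0$. Take $j=0$.
\end{proof}

We next convert $\tau$ into a homology class of genus three. Let $\mathcal X_g$ be the stack of curves of compact type with one marked point and a non-zero tangent vector there. It contains $B\Gamma_{g,1}$ as an open substack. Put
\[
L=\bigoplus_gH_*(\mathcal X_g;H^{\otimes m}),\qquad T=\bigoplus_{h\ge1}H_*(\Mct_{h,1}).
\]
Attach two pointed curves at $0,1\in\mathbb P^1$, and take $\infty$, with a fixed tangent vector, as the new marked point. This makes $T$ a graded commutative ring and $L$ a $T$-module. Smoothing the two nodes shows that $J_0\to L$ commutes with $\sigma$ and $\mu$. We extend this map to
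\[
\phi\colon J\to L.
\]

Let $\mathcal E_j\to B\Gamma_{g,1}$ be the $j$'th fibre power of the universal curve with its marked point removed. The top homology of a fibre is $H^{\otimes j}$, in degree $j$, so there is an edge homomorphism
\[
H_k(\Gamma_{g,1};H^{\otimes m}\otimes H^{\otimes j})\to H_{k+j}(\mathcal E_j;H^{\otimes m}).
\]
Let $\mathcal E_j'\to\mathcal E_j$ be the Fulton-MacPherson blow-up, in which colliding points move onto rational components. It is a proper birational map of smooth stacks, so it has an umkehr map in homology. Attaching a fixed elliptic curve at each of the $j$ points gives a map $\mathcal E'_j\to\mathcal X_{g+j}$.

The composite of these three homomorphisms is invariant under permutation of the points. Permutations act with a sign on the top homology of the fibre, so the composite factors over $\Lambda^jH$. This defines $\phi$.

Points on different summands of a connected sum never collide. Pinching off the new handle therefore shows that
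\begin{equation}\label{phi}
\phi(\sigma w)=\sigma\,\phi(w),\qquad\phi(\tau w)=y\,\phi(w).
\end{equation}
Here $y\in H_2(\Mct_{3,1})$ is represented by a torus of curves. They consist of a fixed pointed elliptic curve with two elliptic tails, attached at points which run around the loops $a$ and $b$. Both loops avoid the marked point.

\begin{lemma}\label{genus3}
In $T$ we have $\mu=c\,y+\sigma u$, for a scalar $c$ and some $u\in H_2(\Mct_{2,1})$.
\end{lemma}
\begin{proof}
We use the known divisor classes, cf.\ \cite{AC}. The group $H^2(\Mct_{3,1})$ is spanned by the Hodge class $\lambda_1$, by $\psi$, and by the divisors $\delta'$ and $\delta''$ on which a curve of genus one, respectively two, splits off away from the marked point. On $\Mct_{2,1}$, the class $\psi$ and the boundary class $\delta$ are independent, and $5\lambda_1=\delta$.

The map $\sigma\colon\Mct_{2,1}\to\Mct_{3,1}$ satisfies
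\[
\sigma^*\lambda_1=\lambda_1,\qquad\sigma^*\psi=0,\qquad\sigma^*\delta'=\delta,\qquad\sigma^*\delta''=-\psi.
\]
So the kernel of $\sigma^*$ is spanned by $\psi$ and $5\lambda_1-\delta'$. A homology class on which these two vanish is divisible by $\sigma$.

Now $\psi$ vanishes on $\mu$ and on $y$, and $\lambda_1$ vanishes on $y$. On the torus, $\delta'$ restricts to $-\psi_1-\psi_2$, where the $\psi_i$ belong to the two attaching points. The tangent bundle of an elliptic curve is trivial, so each $\psi_i$ is the class of the diagonal. The torus $a\times b$ meets the diagonal once, transversally. Thus $\langle5\lambda_1-\delta',y\rangle=\pm2$, and we can choose $c$ so that $5\lambda_1-\delta'$ vanishes on $\mu-cy$.
\end{proof}

\begin{keylemma}\label{key}
Let $z\in J_0$ be pure.
\begin{enumerate}
\item If a power of $\sigma$ kills $z$, then so does a power of $\mu$.
\item If $\tau^Nz\in\sigma J$ for some $N$, then $\mu^{N'}z\in\sigma J_0$ for some $N'$.
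\end{enumerate}
\end{keylemma}
\begin{proof}
(i) By Lemma~\ref{tau} and \eqref{phi}, the image of $z$ in $L$ is killed by powers of $\sigma$ and of $y$. By Lemma~\ref{genus3} it is killed by some $\mu^N$. The class $\mu^Nz$ is pure, so it is already zero in $J_0$, by \eqref{inj}.

(ii) In the same way we get an equation $\mu^Nz=\sigma w$ in $L$. Taking pure components, we may assume $w$ pure. We claim that some $\mu^{N''}w$ comes from a pure class in $J_0$. Given this, \eqref{inj} completes the proof.

A curve in $\mathcal X_g$ consists of the component through the marked point, together with tails of genera $g_1,\dots,g_j$. The curves with a given partition $\pi=(g_1,\dots,g_j)$ form a smooth stratum $\mathcal Z_\pi$. Order the partitions totally, first by increasing sum and then by decreasing number of parts. The union $\mathcal U_\pi$ of the strata up to $\pi$ is open, and $\mathcal Z_\pi$ is closed in it. Connected sum with a smooth surface at the marked point preserves the strata and their normal bundles. So the Gysin map from $\mathcal U_\pi$ to $\mathcal Z_\pi$ commutes with $\sigma$ and $\mu$.

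The stratum $\mathcal Z_\pi$ is a finite quotient of an open substack of $\mathcal E_j\times\prod\Mct_{g_i,1}$, where $\mathcal E_j$ lies over $B\Gamma_{h,1}$ with $h=g-\sum g_i$. On it, $H$ splits according to the components of the curve. The fibrewise chains of $\mathcal E_1$ split as $\Q_\ell\oplus H[1]$, using the tangential base point. Composing the Gysin map with the transfer and the open inclusion, we get a homomorphism
\[
\theta\colon H_*(\mathcal U_\pi;H^{\otimes m})\to\bigoplus_{m'}H_*(\Gamma_{h,1};H^{\otimes m'})\otimes P_{m'},
\]
with finite dimensional graded $\Phi$-modules $P_{m'}$ independent of $h$. It commutes with $\sigma$ and $\mu$, and with taking pure components. By \eqref{inj}, a pure class in its kernel has zero Gysin image, so it comes from $\mathcal U_\pi\smallsetminus\mathcal Z_\pi$.

Suppose that $w$ comes from a pure class $\tilde w$ on $\mathcal U_\pi$, with $\pi$ non-empty. By \eqref{inj}, the pure component of $\sigma\tilde w$ is the image of $\mu^Nz$, on which $\theta$ vanishes. Hence $\sigma\theta(\tilde w)=0$. By (i), applied to each $m'$, some $\mu^a$ kills $\theta(\tilde w)$. So $\mu^aw$ comes from a pure class on the preceding open set. Each partition has finitely many predecessors, and the claim follows by induction.
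\end{proof}

\section{Proof of Theorems~\ref{A} and~\ref{B}}

We recall what is needed about stable cohomology. With coefficients in tensor and exterior powers of $H$, the map $\sigma$ is an isomorphism in each degree for large genus, \cite{Iv}. By \cite{MW} together with \cite{Lo}, \cite{Ka}, the group $H^k(\Gamma_{\infty,1};V^{\otimes m})$ is spanned by products of twisted Miller-Morita-Mumford classes. In genus $g$ these are restrictions of tautological classes in $H^k(\M_{g,1};V^{\otimes m})\subset H^{k+m}(\Cv_g^{m+1})$. In particular, stable classes are pure.

\begin{proof}[Proof of Theorem~\ref{B}(i)]
Suppose that a non-zero pure class $z\in H_k(\Gamma_{g,1};H^{\otimes m})$ vanishes stably. Replacing it by its last non-zero multiple $\sigma^az$ preserves the inequality $2k+m\le2g-3$. So we may assume that $\sigma z=0$. Then a power of $\mu$ kills $z$ by Key Lemma~\ref{key}(i), and this contradicts Proposition~\ref{depth}(i).

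Thus pure homology injects into stable homology. Dually, \eqref{res} maps onto the pure classes.

The Gysin sequence
\[
H^{k-2}(\M_{g,1};V^{\otimes m})\xrightarrow{\ \psi\ }H^k(\M_{g,1};V^{\otimes m})\longrightarrow H^k(\Gamma_{g,1};V^{\otimes m})
\]
is exact on pure parts. By induction on $k$, every pure class in the middle group is tautological. Finally, let $x\in H^k(\M_g;V^{\otimes m})$ be pure, and let $p\colon\M_{g,1}\to\M_g$ be the projection. Then $(2g-2)x=p_*(\psi\cdot p^*x)$, and $p_*$ preserves tautological classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
The part of $J[\sigma^{-1}]$ of any given genus is the stable homology. By \eqref{comm}, $f$ extends to $J[\sigma^{-1}]$, with $f\sigma^a=\sigma^af+a\sigma^{a-1}\tau$ for all integers $a$. Regard $u\in H_k(\Gamma_{\infty,1};H^{\otimes m})$ as an element of genus $g$. For $x$ as in the introduction,
\begin{equation}\label{poly}
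\langle x_G,u\rangle=\langle x,f^{g+1}\sigma^{G-g}u\rangle=\sum_i\binom{g+1}{i}\binom{G-g}{i}\,i!\;\langle x,\tau^if^{g+1-i}u\rangle.
\end{equation}
This is a polynomial in $G$, whose value at $G=g$ is $\langle x,f^{g+1}u\rangle$. Hence $u$ annihilates the Pfaffian relations precisely when $f^{g+1}u=0$. Classes from $\Gamma_{g,1}$ satisfy this equation, and we must prove the converse.

For fixed $k$ and $m$ the converse holds in large genus, and we use downward induction on $g$. If $f^{g+1}u=0$, then $f^{g+2}\sigma u=0$. So $\sigma u$ is the image of a class $z\in H_k(\Gamma_{g+1,1};H^{\otimes m})$, which we may take to be pure. Consider
\[
v=\sum_{i=0}^{g+1}\frac{(-\sigma)^i\,\tau^{g+1-i}f^iz}{i!}\ \in J.
\]
In $J[\sigma^{-1}]$ we have $f^iz=\sigma f^iu+i\tau f^{i-1}u$, so there the sum telescopes to a multiple of $f^{g+1}u=0$.

By Lemma~\ref{tau}, a power of $\tau$ kills $v$. As $v\equiv\tau^{g+1}z$ modulo $\sigma J$, Key Lemma~\ref{key}(ii) shows that some $\mu^{N'}z$ is divisible by $\sigma$. Since $2k+m\le2(g+1)-3$, Proposition~\ref{depth}(ii) shows that $z$ is divisible by $\sigma$. Thus $u$ comes from genus $g$.
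\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The fibrewise K\"unneth decomposition of $H^k(\Cv_g^n)$ is compatible with weights, cf.\ \cite{PTY}. Each summand is obtained from a group $H^{k'}(\M_g;V^{\otimes m})$ with $k'+m\le k$, by pulling back along a projection and multiplying by some of the $\psi_j$. If $k\le g-2$, then $2k'+m\le2g-4$. By Theorem~\ref{B}(i), $W_kH^k(\Cv_g^n)$ is therefore tautological.

The stack $\M_{g,n}$ is open and dense both in $\Cv_g^n$ and in $\Mbar_{g,n}$. So $W_kH^k(\Cv_g^n)$ and $H^k(\Mbar_{g,n})$ have the same image in its cohomology, namely $W_kH^k(\M_{g,n})$. The diagonals restrict to zero, and (i) follows. An algebraic cycle on $\M_{g,n}$ is the restriction of its closure in $\Mbar_{g,n}$, which gives (ii).
\end{proof}

\section{Discussion of the range}\label{discussion}

Some bound on the degree is necessary in Theorem~\ref{A}. The bielliptic locus in $\M_g$ has degree $2g-2$, and van Zelm \cite{vZ} showed that it is not tautological for $g=12$. We do not know whether all pure classes of degree below $2g-2$ are tautological.

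The key lemma holds in every degree, so the bound $g-2$ enters only through Proposition~\ref{depth}. In all degrees, the pure cohomology of $\Gamma_{g,1}$ fails to be tautological exactly when some non-zero pure homology class is killed by a power of $\sigma$ and by a power of $\mu$.

Two further questions are left open. Purity is used in \eqref{inj}, and our argument does not exclude classes of higher weight in degrees between $2g/3$ and $g-2$. Moreover, Theorem~\ref{B}(ii) describes the relations only for surfaces with a boundary circle. We do not deduce the corresponding statement for $\M_g$.

\section{Appendix on boundary circles and coefficients}

\begin{proof}[Proof of Lemma~\ref{gkr}]
Theorem~A of \cite{GKR} states that, rationally,
\[
\mu\colon H_{d-2}(\Gamma_{g-3,1},\Gamma_{g-4,1})\to H_d(\Gamma_{g,1},\Gamma_{g-1,1})
\]
is onto for $5d\le4g-1$, and bijective for $5d\le4g-6$. Thus $H_dY_{g,1}(0)=0$ for $d<4g/5$.

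We extend this bound to all $r$ by induction on $-\chi(F_{g,r})$. For $r\ge2$, choose two points outside the intervals, on different boundary circles. Resolve the four terms of \eqref{square} by the complexes of non-separating collections of arcs between these points. In genus $h$ the complex is $(2h-1)$-connected, by Theorem~\ref{harer}. So the total cofibre of the resolutions maps onto $H_dY_{g,r}(0)$ for $d\le g$.

An orbit of $p\ge1$ arcs is determined by the ordering of their ends, and cutting along them lowers the genus by at most $p-1$. The resulting spectral sequence has terms $H_{d-p+1}Y_{g',r'}(0)$, with $g'\ge g-p+1$ and smaller $-\chi$. These vanish for $d<4g/5$.

Next we use induction on $m$. Form the total cofibre for $F_{g,r}$ with one puncture, with coefficients $H^{\otimes m}$. It is the homotopy orbits of $Y_{g,r+1}(m)$ under rotation of the extra circle, so it has the same vanishing range. By the Birman sequence it is an extension of $Y_{g,r}(m)$ by the suspension of the total cofibre with coefficients $H^{\otimes m}\otimes H_1(F_{g,r})$. So this last cofibre satisfies the lemma, with a larger constant.

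Finally, $H_1(F_{g,r})$ is an extension of $H$ by a trivial module. This gives the statement for $H^{\otimes(m+1)}$, and also for the tensor powers of $H_1(F_{g,r})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} E.~Arbarello and M.~Cornalba. Calculating cohomology groups of moduli spaces of curves via algebraic geometry. \emph{Publ. Math. IH\'ES}, 88, 1998.
\bibitem{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen, and C.~Westerland. Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions. arXiv:2302.07664.
\bibitem{ETW} J.~S. Ellenberg, T.~Tran, and C.~Westerland. Fox-Neuwirth-Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields. arXiv:1701.04541.
\bibitem{EVW} J.~S. Ellenberg, A.~Venkatesh, and C.~Westerland. Homological stability for Hurwitz spaces and the Cohen-Lenstra conjecture over function fields. \emph{Ann. of Math. (2)}, 183, 2016.
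\bibitem{GKR} S.~Galatius, A.~Kupers, and O.~Randal-Williams. $E_2$-cells and mapping class groups. \emph{Publ. Math. IH\'ES}, 130, 2019.
\bibitem{HVW} O.~Harr, M.~Vistrup, and N.~Wahl. Disordered arcs and Harer stability. \emph{Higher Structures}, 8, 2024.
\bibitem{HV} A.~Hatcher and K.~Vogtmann. Tethers and homology stability for surfaces. \emph{Algebr. Geom. Topol.}, 17, 2017.
\bibitem{Iv} N.~V. Ivanov. On the homology stability for Teichm\"uller modular groups: closed surfaces and twisted coefficients. \emph{Contemp. Math.}, 150, 1993.
\bibitem{Ka} N.~Kawazumi. On the stable cohomology algebra of extended mapping class groups for surfaces. \emph{Adv. Stud. Pure Math.}, 52, 2008.
\bibitem{Lo} E.~Looijenga. Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map. \emph{J. Algebraic Geom.}, 5, 1996.
\bibitem{Mad} I.~Madsen. An integral Riemann-Roch theorem for surface bundles. \emph{Adv. Math.}, 225, 2010.
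\bibitem{MW} I.~Madsen and M.~Weiss. The stable moduli space of Riemann surfaces: Mumford's conjecture. \emph{Ann. of Math. (2)}, 165, 2007.
\bibitem{Mo} S.~Morita. Generators for the tautological algebra of the moduli space of curves. \emph{Topology}, 42, 2003.
\bibitem{Mu} D.~Mumford. Towards an enumerative geometry of the moduli space of curves. In \emph{Arithmetic and geometry, Vol.~II}, Progr. Math.~36. Birkh\"auser, 1983.
\bibitem{PTY} D.~Petersen, M.~Tavakol, and Q.~Yin. Tautological classes with twisted coefficients. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 54, 2021.
\bibitem{RW} O.~Randal-Williams. Homology of Hurwitz spaces and the Cohen-Lenstra heuristic for function fields. S\'eminaire Bourbaki, \emph{Ast\'erisque}, 422, 2020.
\bibitem{SV} D.~\c Stefan and C.~Vay. The cohomology ring of the 12-dimensional Fomin-Kirillov algebra. \emph{Adv. Math.}, 291, 2016.
\bibitem{Va} D.~Vaintrob. Moduli of framed formal curves. arXiv:1910.11550.
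\bibitem{vZ} J.~van Zelm. Nontautological bielliptic cycles. \emph{Pacific J. Math.}, 294, 2018.
\bibitem{Wa} N.~Wahl. Homological stability for mapping class groups of surfaces. In \emph{Handbook of moduli, Vol.~III}. International Press, 2013.
\bibitem{Yin} Q.~Yin. Cycles on curves and Jacobians: a tale of two tautological rings. \emph{Algebr. Geom.}, 3, 2016.
\end{thebibliography}

\end{document}
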